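\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label={\upshape \arabic*.},ref=\arabic*}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\ext}{{\wedge}}

\begin{document}

\title[The threshold for monochromatic nonuniform hyperbolicity]{The regularity threshold for monochromatic nonuniform hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how regular a $2$-dimensional cocycle over a hyperbolic system can be if all invariant measures have the same nonzero Lyapunov exponents and yet the cocycle is not uniformly hyperbolic. Let the H\"older exponent at scale $e^{-n}$ be a nonincreasing function $\alpha(n)$. Such cocycles exist if and only if the series $\alpha(2)+\alpha(2^2)+\alpha(2^{2^2})+\cdots$ converges. The same series decides whether constant periodic data determine the exponents of all measures. We also realize one of our examples on a homoclinic class of a $C^1$-diffeomorphism. These results answer four questions of Bochi.
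\end{abstract}

\maketitle

\section{Introduction}

\subsection{Between continuous and H\"older}

Consider a $2$-dimensional linear cocycle over a transitive subshift of finite type (SFT), and suppose that all ergodic measures have the same nonzero Lyapunov exponents. If the cocycle is H\"older, then it is uniformly hyperbolic. This theorem is due to DeWitt and Gogolev \cite{DWG} and to Guysinsky (see the accounts in \cite{Bochi,DWG}). Bochi \cite{Bochi} showed that it is false for continuous cocycles. His construction comes with no explicit modulus of continuity, and he asked for the optimal one.

In this paper we find the threshold. It lies strictly below the H\"older class, but extremely close to it. Locating it requires improving both of the results above.

\subsection{Setting and terminology}

Let $T$ be a homeomorphism of a compact metric space $(X,\dd)$. A \emph{cocycle} is a continuous map $A\colon X\to\GL(d,\R)$, and we write $A^{(n)}(x)\coloneqq A(T^{n-1}x)\cdots A(x)$. The Lyapunov exponents of an ergodic probability measure $\mu$ are denoted $\lambda_1(A,\mu)\ge\dots\ge\lambda_d(A,\mu)$, and those of the orbit of a periodic point $z$ are denoted $\lambda_j(A,z)$. The cocycle is \emph{monochromatic} if its exponents do not depend on $\mu$. It has \emph{constant periodic data} if they do not depend on $z$.

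We recall that $\lambda_1(A,\mu)=\inf_n\frac1n\int\log\|A^{(n)}\|\,d\mu$ is upper semicontinuous in $A$ for the uniform topology, and that (see \cite[Theorem~A.3]{Morris13})
\begin{equation}\label{e.max}
\hat\lambda(A)\coloneqq\lim_{n\to\infty}\frac1n\max_{x\in X}\log\|A^{(n)}(x)\|=\max_{\mu\text{ ergodic}}\lambda_1(A,\mu)\,.
\end{equation}

Let $\SL^\pm(2,\R)$ be the group of $2\times2$ matrices of determinant $\pm1$. For a cocycle with values in this group, ``exponent'' means $\lambda_1$. Such a cocycle is \emph{uniformly hyperbolic} if $\|A^{(n)}(x)\|\ge ce^{\gamma n}$ for some $c,\gamma>0$, all $x$, and all $n\ge0$. This condition is open in the uniform topology. It provides a continuous invariant splitting into a uniformly expanded line and a uniformly contracted line: see \cite[\S3.8]{DF}.

We call $T$ a \emph{hyperbolic base} if it is either a transitive SFT or the restriction of a $C^1$-diffeomorphism to a transitive locally maximal hyperbolic set. Transitive Anosov diffeomorphisms are examples. Shift spaces carry the metric $\dd(x,y)=\exp(-\min\{|i| : x_i\ne y_i\})$.

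We measure regularity by a H\"older exponent that depends on the scale.

\begin{definition}
An \emph{exponent function} is a nonincreasing function $\alpha\colon\{1,2,\dots\}\to(0,1]$. A continuous map $A$ is \emph{$\alpha$-H\"older} if there is $C$ such that, for all $n\ge1$,
\[
\dd(x,y)\le e^{-n}\quad\Rightarrow\quad\|A(x)-A(y)\|\le Ce^{-n\alpha(n)}\,.
\]
\end{definition}

Constant functions $\alpha$ give the usual H\"older classes.

\subsection{The main result}

Consider the tower of exponentials
\[
\tau_0\coloneqq2\,,\qquad\tau_{k+1}\coloneqq2^{\tau_k}\,.
\]

\begin{theorem}\label{t.main}
Let $T\colon X\to X$ be a hyperbolic base, with $X$ infinite. Let $\alpha$ be an exponent function and let $\lambda>0$.
\begin{enumerate}
\item If $\sum_k\alpha(\tau_k)=\infty$, then every $\alpha$-H\"older $\SL^\pm(2,\R)$-cocycle whose periodic orbits all have exponent $\lambda$ is monochromatic and uniformly hyperbolic.
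\item If $\sum_k\alpha(\tau_k)<\infty$, then there is an $\alpha$-H\"older $\SL(2,\R)$-cocycle which is monochromatic with exponent $\lambda$ and is not uniformly hyperbolic.
\end{enumerate}
\end{theorem}

For instance, let $\log^*t\coloneqq\min\{k\ge1:\tau_k\ge t\}$ and take $\alpha(n)=(\log^*n)^{-\gamma}$, with $\gamma>0$. Then monochromatic nonuniform hyperbolicity occurs if and only if $\gamma>1$. In particular, it occurs with modulus of continuity $r^{1/\log\log\cdots\log(1/r)}$, for any number of logarithms.

The examples in \cite{Bochi} involve matrices of determinant $-1$, and it was asked there whether the full $2$-shift carries an example in $\SL(2,\R)$. Part 2 shows that it does. In fact, part 2 holds over every infinite SFT, transitive or not (Remark~\ref{r.SFT}), so it contains the main theorem of \cite{Bochi}.

\subsection{Periodic data and derivative cocycles}

The same series governs the passage from periodic orbits to general measures. Let $\sigma_1\ge\dots\ge\sigma_d$ denote singular values.

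\begin{theorem}\label{t.periodic}
Let $T$, $X$, and $\alpha$ be as in Theorem~\ref{t.main}.
\begin{enumerate}
\item Suppose that $\sum_k\alpha(\tau_k)=\infty$, and let $A\colon X\to\GL(d,\R)$ be $\alpha$-H\"older. Then
\begin{equation}\label{e.BW}
\hat\lambda(A)=\sup\{\lambda_1(A,z):z\text{ periodic}\}\,.
\end{equation}
If $A$ has constant periodic data $\lambda_1\ge\dots\ge\lambda_d$, then for every $j$,
\begin{equation}\label{e.uniform}
\tfrac1n\log\sigma_j(A^{(n)}(x))\to\lambda_j\quad\text{uniformly in }x\,.
\end{equation}
\item Suppose that $\sum_k\alpha(\tau_k)<\infty$, and let $\lambda\ge0$. Then there is an $\alpha$-H\"older $\SL(2,\R)$-cocycle for which every periodic orbit has exponent $\lambda$ and some ergodic measure has exponent at least $\lambda+1$.
\end{enumerate}
\end{theorem}

By the Bochi--Gourmelon criterion \cite[Theorem~A]{BG}, \eqref{e.uniform} yields a dominated splitting of index $j$ whenever $\lambda_j>\lambda_{j+1}$. So part 1 extends the DeWitt--Gogolev theorem on constant periodic data in every dimension.

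For H\"older cocycles, the Berger--Wang formula \eqref{e.BW} follows from Kalinin's periodic approximation theorem \cite{Kalinin}. Backes, Rilho Lemos, and Rocha \cite{BLR} replaced the H\"older hypothesis of that theorem by the existence of continuous holonomies, which we do not assume. Bochi \cite{Isolated} found a continuous counterexample in which all periodic exponents are small. Part 2 makes them all equal, and thereby answers a question from \cite{Bochi}: constant periodic data do not imply that a cocycle is monochromatic.

The remaining question of \cite{Bochi} concerns smooth dynamics, and it has a positive answer.

\begin{theorem}\label{t.diffeo}
There is a $C^1$-diffeomorphism of a compact $4$-manifold with a non-hyperbolic homoclinic class on which the derivative cocycle is monochromatic, with nonzero exponents.
\end{theorem}

\subsection{Why a tower?}

Here is an informal explanation. An orbit segment of length $e^{Cn}$ must repeat some word of length $n$, so part of it can be closed into a periodic orbit. If the segment grows faster than all periodic orbits, then the closing must destroy the excess. For an $\alpha$-H\"older cocycle, this requires cancellations at a rate of order $\alpha$. So the maximal finite-time growth rate drops by about $\alpha(n)$ between times $n$ and $e^{Cn}$, and these drops must be summable. Conversely, a segment built from consecutively numbered words of length $n$ avoids repetitions for an exponentially long time. Our examples exploit this.

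\subsection{Relation to earlier methods}

Bochi starts from a nonuniformly hyperbolic cocycle of Walters over a uniquely ergodic subsystem, and extends it using positivity of matrices. We share with him the use of a hierarchy of words. However, our examples are limits of cocycles whose exponents are exactly $\pm\lambda$ for an algebraic reason, in the spirit of the Anosov--Katok method \cite{AK}. Near-tangencies between stable and unstable directions are created scale by scale, as in the work of Young \cite{Young}.

For rigidity, we prove a finite-time substitute for Kalinin's theorem. It uses a variant of the avalanche principle of Goldstein and Schlag \cite{GS}. It also uses exterior powers to find a gap, a device that appears in Morris's work on the joint spectral radius \cite{Morris10}. The last step is the shadowing argument of DeWitt and Gogolev, carried out at one scale. The slow parametrization in the proof of Theorem~\ref{t.diffeo} resembles one used in \cite{Isolated}.

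\medskip
\noindent\textbf{Notation:} Intervals of times, such as $[i,j)$, consist of integers. Given $x$, the \emph{$A$-product over $[i,j)$} is $A^{(j-i)}(T^ix)$. The letter $C$ denotes positive constants that may change from line to line and never depend on the index $k$.

\section{Scheme of the proof}

\subsection{Existence and rigidity}

An \emph{isolated horseshoe} is a compact invariant set which is the maximal invariant set in some neighborhood of itself, and on which $T$ is topologically conjugate to an SFT of positive entropy. The following theorem is proved in Section~\ref{s.examples}.

\begin{theorem}\label{t.examples}
Let $T$ be a biLipschitz homeomorphism of a compact metric space that has an isolated horseshoe. Let $\alpha$ be an exponent function with $\sum_k\alpha(\tau_k)<\infty$.
\begin{enumerate}
\item For each $\lambda>0$, there is an $\alpha$-H\"older $\SL(2,\R)$-cocycle which is monochromatic with exponent $\lambda$ and is not uniformly hyperbolic.
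\item For each $\lambda\ge0$, there is an $\alpha$-H\"older $\SL(2,\R)$-cocycle $A$ such that all periodic orbits have exponent $\lambda$ and $\hat\lambda(A)\ge\lambda+1$.
\end{enumerate}
\end{theorem}

An \emph{edge shift} is the shift on the bi-infinite paths of a finite directed graph. Every SFT is conjugate to an edge shift by a biLipschitz map. The next theorem is proved in Section~\ref{s.rigidity}, which is independent of Section~\ref{s.examples}.

\begin{theorem}\label{t.rigidity}
Let $T$ be a transitive edge shift and let $\alpha$ be an exponent function with $\sum_k\alpha(\tau_k)=\infty$. Then every $\alpha$-H\"older $\GL(d,\R)$-cocycle satisfies \eqref{e.BW}. If it has constant periodic data, then it also satisfies \eqref{e.uniform}.
\end{theorem}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorems~\ref{t.main} and~\ref{t.periodic}]
An infinite transitive SFT has positive entropy, so it is an isolated horseshoe. An infinite transitive locally maximal hyperbolic set contains a transverse homoclinic orbit of a periodic point. By Smale's homoclinic theorem and local maximality, it contains an isolated horseshoe (see \cite[\S6.5]{KH}). So part 2 of each theorem follows from Theorem~\ref{t.examples} and \eqref{e.max}.

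Every hyperbolic base is the image of a transitive edge shift under a H\"older semiconjugacy $\pi$ (see \cite{Bowen}). Choose $\gamma\in(0,1)$ such that, for large $n$, $\dd(x,y)\le e^{-n}$ implies $\dd(\pi x,\pi y)\le e^{-\lceil\gamma n\rceil}$. Since $\lceil\gamma n\rceil\alpha(\lceil\gamma n\rceil)\ge\gamma n\alpha(n)$, the map $A\circ\pi$ is $(\gamma\alpha)$-H\"older whenever $A$ is $\alpha$-H\"older. If the series diverges, Theorem~\ref{t.rigidity} applies to $A\circ\pi$. Its conclusions pass to $A$, because $\pi$ is onto and sends periodic points to periodic points. This proves part 1 of Theorem~\ref{t.periodic}. Finally, part 1 of Theorem~\ref{t.main} follows from \eqref{e.uniform}.
\end{proof}

\begin{remark}\label{r.SFT}
Theorem~\ref{t.examples} covers every SFT of positive entropy. In an infinite edge shift of zero entropy, some point $x$ has an edge $x_0$ that lies on no cycle. Let $D\coloneqq\mathrm{diag}(e^\lambda,e^{-\lambda})$ and let $R$ be the rotation by $\pi/2$. Put $A(y)\coloneqq DR$ if $y_0=x_0$, and $A(y)\coloneqq D$ otherwise. This locally constant cocycle equals $D$ almost everywhere for every invariant measure. It is not uniformly hyperbolic, since $A^{(2n)}(T^{-n}x)=D^nRD^n=R$.
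\end{remark}

Theorem~\ref{t.diffeo} is deduced in Section~\ref{s.diffeo} from the construction that we now describe.

\section{Shearing triangular cocycles}\label{s.examples}

\subsection{Summary}

In this section we prove Theorem~\ref{t.examples}. Let
\[
U(b,c)\coloneqq\begin{pmatrix}b&c\\0&b^{-1}\end{pmatrix},\qquad L(t)\coloneqq\begin{pmatrix}1&0\\t&1\end{pmatrix}.
\]
We call the upper right entry of a matrix its \emph{corner}. Multiplication by a shear $L(t)$, on either side, preserves the corner. Direct computation gives
\begin{equation}\label{e.identity}
L\Big(\frac{a^{-1}-b^{-1}}{c}\Big)\,U(b,c)\,L\Big(\frac{a-b}{c}\Big)=U(a,c)\,.
\end{equation}
So a large corner allows us to change the diagonal by means of tiny shears.

At stage $k$ there are $\tau_k$ numbered words, and the product along each of them has a large corner. Wherever several of these words occur in consecutive order, we use \eqref{e.identity} to change their diagonals while keeping the product of the diagonals fixed. The Lyapunov exponents are unaffected. On the other hand, the concatenation of all $\tau_k$ words acquires a much larger corner, which is used at the next stage.

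\subsection{Words}

Let $\Omega\subseteq X$ be the isolated horseshoe, identified with an edge shift. For each edge $\mathsf e$, let $\Omega_{\mathsf e}$ be the set of points of $\Omega$ with zeroth coordinate $\mathsf e$. Take $\rho>0$ such that these sets are more than $4\rho$ apart and $\Omega$ is the maximal invariant set in its closed $2\rho$-neighborhood. Define Lipschitz functions on $X$ by
\[
\chi_{\mathsf e}(x)\coloneqq\min\big\{1,\,\max\{0,\,2-\dd(x,\Omega_{\mathsf e})/\rho\}\big\}\,,\qquad\chi\coloneqq\max_{\mathsf e}\chi_{\mathsf e}\,.
\]
The \emph{itinerary} of $x\in X$ is the sequence with $x_i\coloneqq\mathsf e$ if $\chi_{\mathsf e}(T^ix)>0$, and $x_i\coloneqq *$ if $\chi(T^ix)=0$. By isolation and compactness, every sufficiently large integer $p$ has the following property:
\begin{equation}\label{e.isolation}
x_i\ne *\ \text{ for all }|i|\le p\quad\Rightarrow\quad\chi(x)=1\,.
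\end{equation}
(If $X=\Omega$, then $\chi\equiv1$, and the weights defined below are all $0$ or $1$.)

Since the entropy is positive, some vertex has two distinct first-return loops $\gamma$ and $\gamma'$. For $r\ge3$, the three words
\[
u_j\coloneqq\gamma^r\,\gamma'\,\gamma^j\,\gamma'\,\gamma^{2-j}\,\gamma'\qquad(j=0,1,2)
\]
have the same length $p$. Take $r$ so large that \eqref{e.isolation} holds. A nonempty proper suffix of some $u_i$ cannot be a prefix of some $u_j$. Indeed, it would be a concatenation of loops ending with $\gamma'$, so as a prefix of $u_j$ it would begin with $\gamma^r$. But $\gamma^r$ appears in $u_i$ only at the beginning. Hence two occurrences of these words in any sequence are equal or disjoint. We call $u_0,u_1$ \emph{digits} and $u_2$ the \emph{marker}.

We define $\tau_k$ distinct \emph{words of level $k$}, denoted $W_{k,1},\dots,W_{k,\tau_k}$. The words of level $0$ are $u_2u_0$ and $u_2u_1$. The words of level $k+1$ are
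\[
W_{k,1}W_{k,2}\cdots W_{k,\tau_k}\,V\,,
\]
where the \emph{label} $V$ is any of the $2^{\tau_k}=\tau_{k+1}$ concatenations of $\tau_k$ digits. The words of lower levels from which a word is assembled are its \emph{constituents}. The common length $n_k$ of the words of level $k$ satisfies $n_0=2p$ and $n_{k+1}=\tau_k(n_k+p)$. Let $N_k\coloneqq2p\,\tau_0\cdots\tau_{k-1}$. Then $n_k/N_k=1+\sum_{j<k}p/N_j$, and so
\[
2^{k+1}p\le N_k\le n_k\le2N_k\,.
\]
Since $n_{k+1}\ge\tau_k$, we also have $\sum_k\alpha(n_k)<\infty$.

\begin{lemma}\label{l.overlap}
Suppose that occurrences of words of levels $j\le k$ overlap in some sequence. If $j=k$, then they coincide. If $j<k$, then the first is a constituent of the second.
\end{lemma}

\begin{proof}
A word of level $0$ contains the marker only at its beginning, which gives the case $j=k=0$. Assume the statement for two words of level $j$. Let $I$ and $J$ be overlapping occurrences of levels $j$ and $k>j$. If $I$ starts before $J$, then it overlaps the first level-$j$ constituent of $J$. Otherwise the initial marker of $I$ is one of the markers of $J$, and each of these lies in a level-$j$ constituent. In both cases $I$ overlaps a level-$j$ constituent, and so equals it.

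Finally, suppose that two occurrences of level $j+1$ overlap. The initial $W_{j,1}$ of the later one is a constituent of the earlier one. It can only be the first constituent, so the two occurrences coincide.
\end{proof}

Fix $x\in X$. A \emph{block of level $k$} is an interval on which the itinerary spells a word of level $k$, and within distance $(k+1)p$ of which there is no symbol $*$. A time $i$ is a \emph{junction of level $k$} if $[i-n_k,i)$ and $[i,i+n_k)$ are blocks that spell $W_{k,s}$ and $W_{k,s+1}$ for some $s$. A \emph{run of level $k$} is a maximal union of consecutive level-$k$ blocks joined by junctions; it may be a single block.

A run of level $k$ has at most $\tau_k$ blocks, and we call it \emph{complete} if it has exactly $\tau_k$. A complete run cannot be prolonged. So Lemma~\ref{l.overlap} gives:
\begin{equation}\label{e.laminar}
\text{a run that meets a block of higher level is contained in that block.}
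\end{equation}

Define the \emph{weight} $w_k(x)\coloneqq0$ if $0$ is not a junction of level $k$. Otherwise let
\[
w_k(x)\coloneqq\min\big\{\chi(T^ix):-n_k-(k+1)p\le i<n_k+(k+1)p\big\}>0\,.
\]
Similarly, let $w_*(x)\coloneqq\min_{0\le i<p}\chi(T^ix)$ if the marker occupies $[0,p)$, and $w_*(x)\coloneqq0$ otherwise. The function $w_*$ is Lipschitz. Let $\kappa\ge1$ be such that $T^{\pm1}$ are $e^\kappa$-Lipschitz.

\begin{lemma}\label{l.weights}
\begin{enumerate}
\item The function $w_k$ is $Ce^{2\kappa n_k}$-Lipschitz.
\item In a block of level $k$, all markers have weight $1$, and so do all junctions of lower level between its constituents.
\item If $w_k(x)<1$, then $w_k$ vanishes at one of the points $T^{-n_k}x$, $x$, $T^{n_k}x$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $w_k$ is a maximum, over the words $W_{k,s}W_{k,s+1}$, of minima of functions $\chi_{\mathsf e}\circ T^i$ and $\chi\circ T^i$ with $|i|\le2n_k$. This gives the first claim. By \eqref{e.isolation}, $\chi(T^ix)=1$ for all $i$ within distance $kp$ of a block of level $k$, which gives the second. If all three weights in the last claim are positive, then \eqref{e.isolation} and $p\le n_k$ show that every term in the minimum defining $w_k(x)$ equals $1$.
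\end{proof}

\subsection{Fixing the parameters}

Let $\epsilon_\infty\coloneqq0$ for part 1 of Theorem~\ref{t.examples}, and $\epsilon_\infty\coloneqq2$ for part 2. Choose a summable sequence $(s_k)_{k\ge1}$ such that
\[
s_1\ge4\,,\qquad s_{k+1}\ge s_k/2\,,\qquad\alpha(n_{k-1})=o(s_k)\,.
\]
(Start with a positive summable sequence $s'_k$ that has the first and third properties, and let $s_k\coloneqq\sum_{j\le k}2^{j-k}s'_j$.) Define
\[
r_k\coloneqq\Big(\sum_{j>k}s_j\Big)^{1/2},\qquad\epsilon_k\coloneqq\epsilon_\infty+r_k\,,\qquad\delta_k\coloneqq\epsilon_{k-1}-\epsilon_k\,.
\]
Since $r_{k-1}\le\sqrt2\,r_k$, we have $\epsilon_k\delta_k\ge r_ks_k/(r_{k-1}+r_k)\ge s_k/3\ge2^{-k}$. Also $r_k\ge2^{1-k/2}$ and $n_k/n_{k-1}\ge\tau_{k-1}$. Therefore
\begin{equation}\label{e.parameters}
\epsilon_kN_k\ge4\,,\qquad\alpha(n_{k-1})=o(\epsilon_k\delta_k)\,,\qquad n_{k-1}=o(\delta_kn_k)\,.
\end{equation}
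Next, put $b_k\coloneqq e^{\lambda n_k}$ and $a_k\coloneqq b_ke^{\epsilon_kN_k}$, and define
\begin{equation}\label{e.corner}
c_0\coloneqq e^{\lambda(n_0-1)}\,,\qquad c_{k+1}\coloneqq e^{\lambda p\tau_k}\,c_k\,\frac{a_k^{\tau_k}-a_k^{-\tau_k}}{a_k-a_k^{-1}}\,,\qquad\theta_k\coloneqq\frac{a_k}{c_k}\,.
\end{equation}
The fraction in the middle lies between $a_k^{\tau_k-1}$ and $2a_k^{\tau_k-1}$, and $e^{\lambda p\tau_k}a_k^{\tau_k}=a_{k+1}e^{\delta_{k+1}N_{k+1}}$. So $\theta_k/\theta_{k-1}$ lies between $\frac12e^{-\delta_kN_k}$ and $e^{-\delta_kN_k}$. It follows that $(\theta_k)$ decreases and that
\begin{equation}\label{e.theta}
\theta_k\le\theta_0\,e^{-\delta_kn_k/2}\,,\qquad\log\theta_k=o(n_k)\,.
\end{equation}
For the second relation, note that $\sum_{j\le k}\delta_jN_j\le\delta_kN_k+\epsilon_0N_{k-1}$. By \eqref{e.parameters}, $\sum_k\theta_k<\infty$.

\subsection{Definition of the cocycle}

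Consider the positive operator on continuous functions given by
\[
P_kh\coloneqq\frac{b_k\,h\circ T^{n_k}+b_k^{-1}\,h\circ T^{-n_k}}{a_k+a_k^{-1}}\,.
\]
Its norm $q_k$ satisfies $q_k\le2b_k/a_k\le e^{-\epsilon_kN_k/2}\le\frac12$. By the contraction principle, there is a unique continuous $h_k\colon X\to[0,1]$ such that
\begin{equation}\label{e.h}
h_k=1-w_k+w_k\,P_kh_k\,.
\end{equation}
Observe that $h_k=1$ where $w_k=0$, that $h_k=P_kh_k$ where $w_k=1$, and that $h_k\ge P_kh_k$ everywhere. Runs are finite, so for every $x$ there is $j\ge0$ with $h_k(T^{jn_k}x)=1$. Iterating $h_k\ge P_kh_k$, we see that $h_k>0$. Define
\[
\xi_k^+\coloneqq\frac{b_k}{c_k}\Big(\frac{h_k\circ T^{n_k}}{h_k}-1\Big)\,,\qquad\xi_k^-\coloneqq\frac{b_k^{-1}}{c_k}\Big(\frac{h_k\circ T^{-n_k}}{h_k}-1\Big)\,,
\]
\begin{equation}\label{e.xi}
\xi_k\coloneqq\xi_k^++\xi_k^-=\frac1{c_k}\Big((a_k+a_k^{-1})\frac{P_kh_k}{h_k}-b_k-b_k^{-1}\Big)\,.
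\end{equation}
From $0<P_kh_k\le h_k$ we get
\begin{equation}\label{e.small}
|\xi_k^+|,\ |\xi_k^-|,\ |\xi_k|\le2\theta_k\,.
\end{equation}
Furthermore, $\xi_k^+(x)=0$ unless $[0,n_k)$ is a block of level $k$, and $\xi_k^-(x)=0$ unless $[-n_k,0)$ is one.

The cocycle we are looking for is
\[
A(x)\coloneqq U(e^\lambda,w_*(x))\,L\Big(\sum_{j\ge0}\xi_j(x)\Big)\,.
\]
Products are easier to compute for the cocycles
\[
B_k(x)\coloneqq L\Big(\sum_{j<k}\xi_j^-(Tx)\Big)\,U(e^\lambda,w_*(x))\,L\Big(\sum_{j<k}\xi_j^+(x)\Big)
\]
and for their uniform limit $B$. The continuous map $L(\sum_j\xi_j^-)$ conjugates $A$ to $B$. So $A$ and $B$ have the same exponents, and one is uniformly hyperbolic if and only if the other is. We prove the regularity of $A$, and all the other properties for $B$.

\subsection{Regularity}

The key point is that $\xi_k$ is constant on junctions of weight $1$, although $h_k$ may be tiny there.

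\begin{lemma}\label{l.modulus}
There is $K\ge\epsilon_0$ such that, for all $k$ and $n$, if $\dd(x,y)\le e^{-n}$, then
\[
|\xi_k(x)-\xi_k(y)|\le4\theta_k\min\big\{1,\ e^{Kn_k-\epsilon_kn/K}\big\}\,.
\]
\end{lemma}

\begin{proof}
The bound $4\theta_k$ comes from \eqref{e.small}. Let
\[
\Delta_j\coloneqq\max_{|i|\le j}|h_k(T^{in_k}x)-h_k(T^{in_k}y)|\le1\,.
\]
By \eqref{e.h} and Lemma~\ref{l.weights}, $\Delta_j\le Ce^{\kappa(j+2)n_k-n}+q_k\Delta_{j+1}$. Iterate this $r\coloneqq\lfloor n/(2\kappa n_k)\rfloor$ times. Since $q_k\le\min\{\frac12,e^{-\epsilon_kn_k/4}\}$, we obtain
\[
\Delta_1\le Ce^{2\kappa n_k-n/2}+q_k^r\le e^{Cn_k-\epsilon_kn/C}\,.
\]
If $w_k(x)=w_k(y)=1$, then $\xi_k(x)=\xi_k(y)$ by \eqref{e.xi}. Otherwise we may assume that $w_k(x)<1$. By Lemma~\ref{l.weights}, $h_k$ equals $1$ at one of the points $x$, $T^{\pm n_k}x$. Using $h_k\ge P_kh_k$, we get $h_k(x)\ge1/(2a_k^2)\ge e^{-Cn_k}$. Since $P_kh_k(y)\le h_k(y)$,
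\[
\Big|\frac{P_kh_k(x)}{h_k(x)}-\frac{P_kh_k(y)}{h_k(y)}\Big|\le\frac{|P_kh_k(x)-P_kh_k(y)|+|h_k(x)-h_k(y)|}{h_k(x)}\le2e^{Cn_k}\Delta_1\,.
\]
The lemma now follows from \eqref{e.xi}.
\end{proof}

\begin{lemma}
The map $A$ is $\alpha$-H\"older.
\end{lemma}

\begin{proof}
Each $\xi_k$ is H\"older by Lemma~\ref{l.modulus}, and $\alpha(n)\to0$. So we may ignore finitely many $k$. Let $k$ be large and let $\dd(x,y)\le e^{-n}$.

If $n\ge2K^2n_k/\epsilon_k$, then $n\ge n_k$, and \eqref{e.parameters} gives
\[
Kn_k-\frac{\epsilon_kn}{K}\le-\frac{\epsilon_kn}{2K}\le-n\alpha(n_{k-1})\le-n\alpha(n)\,.
\]
If $n<2K^2n_k/\epsilon_k$, then we distinguish whether $n\le n_{k-1}$ and use \eqref{e.parameters} again:
\[
n\alpha(n)\le\max\Big\{n_{k-1},\ \frac{2K^2n_k\,\alpha(n_{k-1})}{\epsilon_k}\Big\}\le\frac{\delta_kn_k}{4}\,.
\]
In both cases, Lemma~\ref{l.modulus} and \eqref{e.theta} yield
\[
|\xi_k(x)-\xi_k(y)|\le4\theta_0\,e^{-\delta_kn_k/4}\,e^{-n\alpha(n)}\,.
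\]
These bounds are summable in $k$. Since $w_*$ is Lipschitz, the lemma follows.
\end{proof}

\subsection{Products}

\begin{lemma}\label{l.products}
The $B_k$-product over a block of level $k$ is $U(b_k,c_k)$. The $B_{k+1}$-product over a run of level $k$ with $r$ blocks is $U(b_k^r,c)$ for some $c$.
\end{lemma}

\begin{proof}
A block of level $0$ contains one marker, at its beginning and with weight $1$. So the first statement holds for $k=0$. Assume it for some $k$.

Let $[i,i+n_k)$ be a block of level $k$. Blocks of equal level do not overlap, so passing from $B_k$ to $B_{k+1}$ only adds one shear at each end. By \eqref{e.identity}, the $B_{k+1}$-product over the block is
\begin{equation}\label{e.block}
L\big(\xi_k^-(T^{i+n_k}x)\big)\,U(b_k,c_k)\,L\big(\xi_k^+(T^ix)\big)=U\Big(b_k\frac{h_k(T^{i+n_k}x)}{h_k(T^ix)},\,c_k\Big)\,.
\end{equation}
Along a run the diagonal entries telescope, and $h_k=1$ at both ends. This proves the second statement.

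A block of level $k+1$ consists of a complete run followed by a label. The junctions of the run have weight $1$, so at each of them $\xi_k$ takes the value $t\coloneqq(a_k+a_k^{-1}-b_k-b_k^{-1})/c_k$. Hence the product over the run has the same corner as $M^{\tau_k}$, where $M\coloneqq U(b_k,c_k)L(t)$. The matrix $M$ has determinant $1$, trace $a_k+a_k^{-1}$, and corner $c_k$. By the Cayley--Hamilton theorem, the corner of $M^{\tau_k}$ is $c_k(a_k^{\tau_k}-a_k^{-\tau_k})/(a_k-a_k^{-1})$.

The label meets no marker and no block of level at most $k$, so the product over it is $U(e^{\lambda p\tau_k},0)$. Comparing with \eqref{e.corner}, we obtain the first statement for $k+1$.
\end{proof}

By \eqref{e.laminar}, any two runs are nested or disjoint. The \emph{$k$-pieces} are the maximal sets among the runs of level less than $k$ and the singletons. They partition $\Z$ into intervals of length at most $n_k$.

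\begin{lemma}\label{l.pieces}
There are numbers $M_k\ge1$, independent of $x$, such that the $B_k$-product over a $k$-piece of length $m$ is $U(e^{\lambda m},c)$ with $|c|\le M_ke^{\lambda m}$. If $\epsilon_\infty=0$, then $\log M_k=o(n_k)$.
\end{lemma}

\begin{proof}
Over a singleton piece the product is $U(e^\lambda,c)$ with $|c|\le1$. If the piece is a run of level $j<k$, then by \eqref{e.laminar} it meets no block of level strictly between $j$ and $k$. So $B_k=B_{j+1}$ along it, and Lemma~\ref{l.products} gives the form of the product.

By \eqref{e.small} and $b_j\le\theta_0c_j$, each matrix \eqref{e.block} of level $j$ has norm at most $Cc_j$. So we can take $M_k\coloneqq\max_{j<k}(Cc_j/b_j)^{\tau_j}$, and $M_0\coloneqq1$. If $\epsilon_\infty=0$, then \eqref{e.theta} gives $\log(c_j/b_j)=\epsilon_jN_j-\log\theta_j=o(n_j)$. Since $\tau_jn_j\le n_{j+1}$, the last claim follows.
\end{proof}

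Multiplying these triangular matrices, we find constants $C_k$ such that
\begin{equation}\label{e.growth}
C_k^{-1}e^{\lambda n}\le\|B_k^{(n)}(x)\|\le C_k\,n\,e^{\lambda n}\qquad\text{for all $x\in X$ and $n\ge1$.}
\end{equation}

\subsection{The Lyapunov exponents}

\begin{proof}[Proof of Theorem~\ref{t.examples}]
By Lemma~\ref{l.overlap}, an orbit of period less than $n_k$ has no block of level $k$ or higher. So $B=B_k$ along it. By \eqref{e.growth}, every periodic orbit has exponent $\lambda$.

Let $z_k\in\Omega$ be the periodic point obtained by repeating $W_{k,1}$, starting at time $0$. By Lemma~\ref{l.overlap}, its orbit has no junction of level $k$ or higher. Therefore
\begin{equation}\label{e.zk}
B^{(n_k)}(z_k)=U(b_k,c_k)\,.
\end{equation}
If $\epsilon_\infty=2$, then $\log c_k=\lambda n_k+\epsilon_kN_k-\log\theta_k\ge(\lambda+1)n_k-C$. So $\hat\lambda(B)\ge\lambda+1$, which proves part 2.

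Now let $\epsilon_\infty=0$ and $\lambda>0$. The angle between the eigenlines of \eqref{e.zk} has tangent $(b_k-b_k^{-1})/c_k\le\theta_k$, which tends to $0$. A continuous splitting has angles bounded below, so $B$ is not uniformly hyperbolic.

Let $\mu$ be an ergodic measure. By \eqref{e.growth} and upper semicontinuity,
\[
\lambda_1(B,\mu)\ge\limsup_{k\to\infty}\lambda_1(B_k,\mu)=\lambda\,.
\]
For the opposite inequality, fix $k$. Products of $B$ are obtained from those of $B_k$ by inserting a shear $L(t)$, with $|t|\le C$, at each time when a block of level at least $k$ starts or ends. By \eqref{e.laminar}, these times separate $k$-pieces. Blocks of equal level are disjoint, so Birkhoff's theorem shows that along $\mu$-almost every orbit these times have frequency at most $\sum_{j\ge k}2/n_j\le4/n_k$.

Equip $\R^2$ with the norm $\max\{|v_1|,\,n_kM_k|v_2|\}$. By Lemma~\ref{l.pieces}, the $B_k$-product over a piece of length $m$ has operator norm at most $e^{\lambda m}(1+1/n_k)$. Each inserted shear has operator norm at most $1+Cn_kM_k$. Thus
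\[
\lambda_1(B,\mu)\le\lambda+\frac1{n_k}+\frac4{n_k}\log(1+Cn_kM_k)\,.
\]
The right-hand side tends to $\lambda$ as $k\to\infty$. This proves part 1.
\end{proof}

\section{Closing orbits at good scales}\label{s.rigidity}

\subsection{Summary}

In this section we prove Theorem~\ref{t.rigidity}. So $T$ is a transitive edge shift with set of edges $\mathsf E$, the cocycle $A$ is $\alpha$-H\"older, and $\sum_k\alpha(\tau_k)=\infty$.

We first find a window of scales across which the maximal growth rates drop by much less than $\alpha$. An orbit segment of maximal growth then has few cancellations, and we close part of it into a periodic orbit that grows almost as fast (Lemma~\ref{l.closing}). This bounds all products at a definite scale, with an error much smaller than $\alpha$. Shadowing then gives matching lower bounds.

\subsection{An avalanche lemma}

We need a form of the avalanche principle in which the constants vary from one factor to the next.

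\begin{lemma}\label{l.avalanche}
Let $M_0,M_1,\dots$ be square matrices of norm at most $1$, and let $\vartheta_0,\vartheta_1,\dots$ be positive numbers. Suppose that, for all $s\ge0$,
\[
\|M_{s+1}M_s\|\ge\vartheta_s\qquad\text{and}\qquad\|\ext^2M_{s+1}\|\le\vartheta_s\vartheta_{s+1}/4\,.
\]
Then $\|M_r\cdots M_0\|\ge\prod_{s<r}(\vartheta_s/2)$ for all $r\ge1$.
\end{lemma}

\begin{proof}
If $\|M\|\le1$, then decomposing a vector $z$ along $y$ and $y^\perp$ shows that
\[
\|Mz\|\,\|y\|\le\|My\|\,\|z\|+\|y\wedge z\|\,.
\]
Take $M=M_{s+1}$, $y=M_sv$, and $z=M_sv'$, where $v'$ is a unit vector most expanded by $M_{s+1}M_s$. We obtain, for every $v$,
\begin{equation}\label{e.four}
\|M_{s+1}M_sv\|\ge\vartheta_s\|M_sv\|-\|\ext^2M_s\|\,\|v\|\,.
\end{equation}
Choose a unit vector $v_0$ with $\|M_1M_0v_0\|\ge\vartheta_0$, and let $v_{s+1}\coloneqq M_sv_s$. We claim that $\|v_{s+2}\|\ge\frac12\vartheta_s\|v_{s+1}\|$ for all $s$. This is clear for $s=0$. If it holds for $s-1$, then $\|\ext^2M_s\|\,\|v_s\|\le\frac12\vartheta_s\|v_{s+1}\|$, and \eqref{e.four} gives it for $s$. Since $\|v_2\|\ge\vartheta_0$, the lemma follows.
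\end{proof}

\subsection{Fixing the scales}

For $1\le j\le d$, let
\[
\beta_j(n)\coloneqq\frac1n\max_{x\in X}\log\|\ext^jA^{(n)}(x)\|\,.
\]
Since $\tau_k$ divides $\tau_{k+1}$, the bounded sequence $\beta_j(\tau_k)$ is nonincreasing in $k$. Fix $0<\eta\le\frac1{100}$. Call $k$ \emph{good} if
\begin{equation}\label{e.good}
\frac1{k^2}+\sum_{j=1}^d\big(\beta_j(\tau_k)-\beta_j(\tau_{k+3})\big)\le\eta\,\alpha(\tau_{k+3})\,.
\end{equation}
The left-hand side is summable in $k$ and the right-hand side is not. So there are infinitely many good $k$. This is the only use of the divergence hypothesis.

Fix a large good $k$, and write
\[
\ell\coloneqq\tau_k\,,\qquad m\coloneqq\tau_{k+1}=2^\ell\,,\qquad N\coloneqq\tau_{k+3}=2^{2^m}\,,\qquad\varepsilon\coloneqq\eta\,\alpha(N)\,.
\]
Then $k^{-2}\le\varepsilon\le\eta$. Since $k$ is large, we may use freely that
\begin{equation}\label{e.absorb}
C\,l\,e^{C\ell}\le e^{\varepsilon l}\quad\text{for all }l\ge m\,.
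\end{equation}
Abbreviate $\beta_j\coloneqq\beta_j(\ell)$, and set $\beta_0\coloneqq0$. Define
\[
G_j\coloneqq e^{-\beta_j}\,\ext^jA\,,\qquad g_j\coloneqq2\beta_j-\beta_{j-1}-\beta_{j+1}\ \ (1\le j<d)\,,\qquad g_d\coloneqq+\infty\,.
\]
For $j<d$ and any matrix $M$, we have $\|\ext^2\ext^jM\|=\|\ext^{j-1}M\|\,\|\ext^{j+1}M\|$. For $j=d$ the left-hand side is zero. Therefore
\begin{equation}\label{e.normalized}
\|G_j^{(l)}(x)\|\le1\quad\text{and}\quad\|\ext^2G_j^{(l)}(x)\|\le e^{-g_jl}\qquad\text{if $l$ is a positive multiple of $\ell$.}
\end{equation}
In particular, $\|G_j^{(l)}(x)\|\le e^{C\ell}$ for all $l\ge0$.

\begin{lemma}\label{l.compare}
Let $l\ge m$ and $l/9\le h\le N$. If $x$ and $y$ agree on $[-h,l+h)$, then
\[
\|G_j^{(l)}(x)-G_j^{(l)}(y)\|\le\exp\Big(-\Big(\frac1{9\eta}-1\Big)\varepsilon l\Big)\,.
\]
\end{lemma}

\begin{proof}
For $0\le i<l$, we have $\|G_j(T^ix)-G_j(T^iy)\|\le Ce^{-h\alpha(h)}\le Ce^{-\varepsilon h/\eta}$. Replacing the factors one at a time bounds the difference of the products by $Cle^{C\ell}e^{-\varepsilon h/\eta}$. Now use \eqref{e.absorb}.
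\end{proof}

\subsection{Finding a fast periodic orbit}

\begin{lemma}\label{l.closing}
If $g_j\ge200\varepsilon$, then there is a periodic point $z$ such that
\[
\lambda_1(A,z)+\dots+\lambda_j(A,z)\ge\beta_j-16\varepsilon\,.
\]
\end{lemma}

\begin{proof}
Write $G\coloneqq G_j$ and $Q\coloneqq N/m$. We must find $z$ with $\lambda_1(G,z)\ge-16\varepsilon$. For an interval $I=[i,i')$, let $mI\coloneqq[mi,mi')$.

\emph{Step 1: Choosing the times.} By \eqref{e.good}, there are a point $x$ and a unit vector $v$ with $\|G^{(N)}(x)v\|\ge e^{-\varepsilon N}$. For $0\le i<Q$, let
\[
f(i)\coloneqq\log\|G^{(im)}(x)v\|-\log\|G^{((i+1)m)}(x)v\|\,.
\]
Then $f\ge0$ by \eqref{e.normalized}, and $\sum_if(i)\le\varepsilon mQ$. For every interval $I\subseteq[0,Q)$, the $G$-product along $x$ over $mI$ has norm at least $\exp(-\sum_If)$.

Call an index \emph{regular} if $\sum_If\le4\varepsilon m|I|$ for every interval $I\subseteq[0,Q)$ that contains it. The other indices are covered by intervals that violate this inequality. A minimal such cover has multiplicity at most $2$, so at most $Q/2$ indices are not regular.

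We have $Q/2-1>4|\mathsf E|^{4m}$. By the pigeonhole principle, there are regular indices $1\le i_0<i_1<Q$, congruent modulo $4$, such that $T^{i_0m}x$ and $T^{i_1m}x$ agree on $[-2m,2m)$. Let $q\coloneqq i_1-i_0\ge4$. Let $z$ be the point of period $qm$ that agrees with $x$ on $m[i_0,i_1)$. Then $z\in X$, and $z$ agrees with $x$ on $m[i_0-2,i_1+2)$.

\emph{Step 2: Subdividing the period.} Take $r\ge1$ with $3\cdot2^r-2\le q<3\cdot2^{r+1}-2$. Split $[i_0,i_1)$ into consecutive intervals of lengths
\[
1,\ 2,\ \dots,\ 2^{r-1},\ q',\ 2^{r-1},\ \dots,\ 2,\ 1\,,\qquad\text{where }2^r\le q'<2^{r+2}\,.
\]
Extend this periodically to a partition $(J_s)_{s\in\Z}$ of $\Z$. The lengths of adjacent intervals differ by a factor of at most $8$. Let $M_s$ be the $G$-product along $z$ over $mJ_s$, and let $I_s\coloneqq J_s\cup J_{s+1}$. We claim that
\begin{equation}\label{e.pairs}
\|M_{s+1}M_s\|\ge\vartheta_s\coloneqq e^{-7\varepsilon m|I_s|}\,.
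\end{equation}

By periodicity, we may assume that either $I_s=\{i_0-1,i_0\}$ or $I_s\subseteq[i_0,i_1)$. Let $u\coloneqq\min\{|J_s|,|J_{s+1}|\}$, so that $2u\le|I_s|\le9u$. If $I_s\subseteq[i_0,i_1)$, then it leaves exactly $u-1$ indices of $[i_0,i_1)$ on one side and at least that many on the other. So in both cases:
\begin{itemize}
\item $I_s$ is contained in an interval of length at most $|I_s|+u\le\frac32|I_s|$ that lies in $[0,Q)$ and contains $i_0$ or $i_1$;
\item $z$ and $x$ agree on the $um$-neighborhood of $mI_s$.
\end{itemize}
Let $l\coloneqq m|I_s|$. By the first property and regularity, the product along $x$ over $mI_s$ has norm at least $e^{-6\varepsilon l}$. By the second property and Lemma~\ref{l.compare}, it differs from $M_{s+1}M_s$ by at most $e^{-10\varepsilon l}$. This proves \eqref{e.pairs}.

\emph{Step 3: Multiplying.} We have $|I_{s-1}|+|I_s|\le18|J_s|$. So \eqref{e.normalized} gives $\|M_s\|\le1$ and
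\[
\|\ext^2M_s\|\le e^{-200\varepsilon m|J_s|}\le\tfrac14e^{-126\varepsilon m|J_s|}\le\tfrac14\vartheta_{s-1}\vartheta_s\,.
\]
Thus Lemma~\ref{l.avalanche} applies. Now $\vartheta_s/2\ge e^{-8\varepsilon m|I_s|}$, and the lengths $|I_s|$ add up to $2q$ over one period. Hence $\lambda_1(G,z)\ge-16\varepsilon$.
\end{proof}

A maximum principle removes the gap hypothesis. Let $D\coloneqq16+25d^2$.

\begin{lemma}\label{l.upper}
Let $0=S_0,S_1,\dots,S_d$ be a concave sequence such that $\lambda_1(A,z)+\dots+\lambda_j(A,z)\le S_j$ for all $j$ and all periodic $z$. Then $\beta_j\le S_j+D\varepsilon$ for all $j$.
\end{lemma}

\begin{proof}
Let $y_j\coloneqq\beta_j-S_j-100\varepsilon j(d-j)$ for $0\le j\le d$. It suffices to show that $\max_jy_j\le16\varepsilon$. Let $j$ attain the maximum. If $j=0$, then $y_j=0$. If $0<j<d$, then concavity of $S$ gives
\[
0\ge y_{j-1}-2y_j+y_{j+1}\ge-g_j+200\varepsilon\,.
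\]
So $g_j\ge200\varepsilon$, and this also holds if $j=d$. By Lemma~\ref{l.closing}, $y_j\le\beta_j-S_j\le16\varepsilon$.
\end{proof}

\subsection{Uniform convergence}

\begin{proof}[Proof of Theorem~\ref{t.rigidity}]
Let $\lambda^*\coloneqq\sup_z\lambda_1(A,z)$. Lemma~\ref{l.upper} with $S_j=j\lambda^*$ gives $\lambda^*\le\hat\lambda(A)\le\beta_1\le\lambda^*+D\eta$. Since $\eta$ is arbitrarily small, \eqref{e.BW} follows.

Now assume that the periodic data are constant, and let $S_j\coloneqq\lambda_1+\dots+\lambda_j$. Then
\begin{equation}\label{e.sandwich}
S_j\le\hat\lambda(\ext^jA)\le\beta_j\le S_j+D\varepsilon\,.
\end{equation}
In particular, $\hat\lambda(\ext^jA)=S_j$ for every $j$.

Consider an index $j$ such that $j=d$ or $\lambda_j>\lambda_{j+1}$, and write $G\coloneqq G_j$. Take $\eta$ small in terms of $d$ and $\lambda_j-\lambda_{j+1}$. Given $x\in X$, transitivity provides a point $z$ of period $P\in[6m,6m+C]$ that agrees with $x$ on $[-2m,4m)$. The norm dominates the spectral radius, so
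\[
e^{-D\varepsilon P}\le e^{(S_j-\beta_j)P}\le\|G^{(P)}(z)\|\le e^{C\ell}\,\|G^{(2m)}(z)\|\,.
\]
Hence $\|G^{(2m)}(z)\|\ge e^{-7D\varepsilon m}$. As $\eta$ is small, Lemma~\ref{l.compare} gives
\[
\|G^{(2m)}(x)\|\ge\vartheta\coloneqq e^{-8D\varepsilon m}\qquad\text{for every }x\in X\,.
\]
If $j<d$, then \eqref{e.sandwich} gives $g_j\ge\lambda_j-\lambda_{j+1}-2D\varepsilon\ge17D\varepsilon$. So in all cases $\|\ext^2G^{(m)}\|\le\vartheta^2/4$ everywhere. Applying Lemma~\ref{l.avalanche} to the matrices $G^{(m)}(T^{sm}x)$, we get $\|G^{(rm)}(x)\|\ge e^{-9D\varepsilon rm}$ for all $x$ and $r\ge2$. Therefore
\[
\liminf_{n\to\infty}\frac1n\min_{x\in X}\log\|\ext^jA^{(n)}(x)\|\ge S_j-9D\eta\,.
\]
Letting $\eta\to0$, we conclude that $\frac1n\log\|\ext^jA^{(n)}\|\to S_j$ uniformly for these indices $j$. This is also true, trivially, for $j=0$.

Between two consecutive such indices, $j\mapsto S_j$ is affine, while $j\mapsto\log\|\ext^jA^{(n)}(x)\|$ is concave. So the uniform lower bound extends to every $j$, and we already have the uniform upper bound. Taking differences in $j$ gives \eqref{e.uniform}.
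\end{proof}

\section{A monochromatic homoclinic class}\label{s.diffeo}

In this section we prove Theorem~\ref{t.diffeo}. Let $f$ be Smale's smooth horseshoe diffeomorphism of $S^2$. It has an isolated invariant set $\Omega$, conjugate to the full $2$-shift, on which $Df=\pm\mathrm{diag}(5,\frac15)$ in a chart. Every orbit outside $\Omega$ tends to a sink in the future or to a source in the past.

Carry out the construction of Section~\ref{s.examples} with $X=S^2$, $T=f$, $\alpha(n)=1/n$, $\lambda>0$, and $\epsilon_\infty=0$. Then $B$ is monochromatic, and by \eqref{e.growth} each $B_k$ is uniformly hyperbolic.

\subsection{A path of cocycles}

\begin{lemma}\label{l.path}
There is a smooth map $(s,x)\in[0,\infty)\times S^2\mapsto H_s(x)\in\SL(2,\R)$ such that $H_s=U(e^\lambda,0)$ for $s\le1$, each $H_s$ is uniformly hyperbolic over $f$, and $H_s\to B$ uniformly as $s\to\infty$.
\end{lemma}

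\begin{proof}
Join $U(e^\lambda,0)$ to $B_0$ by the uniformly hyperbolic cocycles $U(e^\lambda,tw_*)$, $0\le t\le1$. Join $B_k$ to $B_{k+1}$ by replacing $h_k$ with $h\coloneqq1-t+th_k$ in the definition of $B_{k+1}$.

The function $h$ is positive, equals $1$ where $w_k=0$, and satisfies $P_kh\le h$. So \eqref{e.small} and \eqref{e.block} remain valid. Thus the products over $(k+1)$-pieces of length $m$ still have the form $U(e^{\lambda m},c)$, which implies uniform hyperbolicity.

By \eqref{e.small}, the concatenation of these paths converges uniformly to $B$. Precede it by a constant path. Since uniform hyperbolicity is an open condition, a sufficiently fine smooth approximation, unchanged for $s\le1$, has the required properties.
\end{proof}

\subsection{The diffeomorphism}

Let $\varphi\colon\R\to[0,\infty)$ be a smooth, nondecreasing, unbounded function that vanishes on $(-\infty,0]$. We take it \emph{slow}, meaning that $\varphi'\le\zeta\circ\varphi$ for a sufficiently small positive continuous function $\zeta$. Such a $\varphi$ exists for every $\zeta$. Define $F$ on $S^2\times\R^2$ by
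\[
F(x,v)\coloneqq\big(f(x),\,H_{\varphi(-\log\|v\|)}(x)\,v\big)\quad\text{if }v\ne0\,,\qquad F(x,0)\coloneqq(f(x),0)\,.
\]

Write $t=-\log\|v\|$ and $s=\varphi(t)$. The $v$-derivative of the second component differs from $H_s(x)$ by at most $\varphi'(t)\|\partial_sH_s\|$. Its $x$-derivative has norm at most $e^{-t}\|\partial_xH_s\|$. For slow $\varphi$, both quantities tend to $0$ uniformly as $v\to0$, and the first is always less than $1/(2\sup\|H^{-1}\|)$. Hence $F$ is $C^1$, and
\begin{equation}\label{e.DF}
DF(x,0)=Df(x)\oplus B(x)\,.
\end{equation}
Each fiber map is a proper local diffeomorphism of $\R^2$, and therefore a diffeomorphism. So $F$ is a diffeomorphism. For $\|v\|\ge1$ it equals $f\times U(e^\lambda,0)$, so it extends to a $C^1$-diffeomorphism of $S^2\times\R\mathrm P^2$.

\begin{lemma}\label{l.escape}
If $\varphi$ is slow enough, then every point of $S^2\times\R^2$ whose full orbit is bounded lies in $S^2\times\{0\}$.
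\end{lemma}

\begin{proof}
By uniform hyperbolicity, for each $s$ there is $n$ such that, for all $x$ and $v$, either $n$ forward or $n$ backward iterates of $H_s$ multiply $\|v\|$ by at least $3$. By compactness, for each integer $j\ge0$ there are $\nu_j\ge1$ and $\rho_j\in(0,1)$ with the following property. For every $s\in[j,j+1]$, this statement holds with some $n\le\nu_j$ and with the factor $2$, even if at each step $s$ is replaced by a parameter within $\rho_j$ of $s$.

Along orbits of $F$, the number $t$ changes by at most a constant $C$ per step. Require that $\varphi'\le\rho_j/(C\nu_j)$ wherever $\varphi\in[j-1,j+2]$. Then every point $(x,v)$ with $v\ne0$ has an iterate whose second component has norm at least $2\|v\|$. Repeating this, we see that its orbit is unbounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.diffeo}]
Let $z\in\Omega$ be a fixed point of $f$. By \eqref{e.DF}, $(z,0)$ is a hyperbolic fixed point of $F$. Any point homoclinic to it has a bounded orbit in $S^2\times\R^2$. By Lemma~\ref{l.escape}, it has the form $(x,0)$. Then $x$ is homoclinic to $z$, so $x\in\Omega$.

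Conversely, let $x\in\Omega$ be homoclinic to $z$. Its itinerary is constant outside a finite set, so it contains finitely many markers. Hence $B=B_k$ on the closure of its orbit, for large $k$. By \eqref{e.DF}, the closure of the orbit of $(x,0)$ is a hyperbolic set, and so $(x,0)$ is a transverse homoclinic point. Such points $x$ are dense in $\Omega$. Therefore the homoclinic class of $(z,0)$ is $\Omega\times\{0\}$.

By \eqref{e.DF}, every ergodic measure on this class has exponents $\pm\log5$ and $\pm\lambda$. By \eqref{e.zk}, the angle between the stable and unstable spaces of the periodic points $(z_k,0)$ tends to $0$. So the class is not hyperbolic.
\end{proof}

\section{Questions}

Theorem~\ref{t.periodic} treats the largest exponent over all measures. Kalinin's theorem approximates the exponents of each ergodic measure separately, and our finite-time argument does not give this.

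\begin{question}
Does the full periodic approximation theorem hold in the $\alpha$-H\"older class for some exponent function $\alpha$ that tends to zero?
\end{question}

The diffeomorphism of Section~\ref{s.diffeo} uses two dimensions for the horseshoe and two for the cocycle, and it is only $C^1$.

\begin{question}
Does Theorem~\ref{t.diffeo} hold on a surface? Does it hold, in some dimension, for a diffeomorphism with H\"older derivative?
\end{question}

\end{document}
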